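\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bfP}{\mathbf P}
\newcommand{\Ie}{\mathcal I_e}
\newcommand{\one}{\mathbf 1}
\newcommand{\mn}{\mathrm{min}}
\newcommand{\mx}{\mathrm{max}}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=3pt}

\begin{document}

\title[Stationary states of half-line exclusion]{The stationary states of the open exclusion process on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stationary distributions of exclusion processes on the half-line with a reservoir at the boundary. For arbitrary bounded, uniformly connected jump rates of finite range, an extremal stationary distribution is determined by its flux. The extremal distributions are totally ordered, and each is realized by a function of the Poisson clocks. When the rates are translation invariant away from the boundary, we list all extremal distributions and identify the one selected by any initial configuration with an asymptotic density. In particular, the family constructed by Liggett in the 1970s for the half-line ASEP is complete, and its analogue is complete for all injection and ejection rates. No exact solvability is used.
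\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the \emph{exclusion process}, particles perform random walks on a lattice and jumps to occupied sites are suppressed. Its one-dimensional asymmetric versions are basic models of transport and of growth in the Kardar--Parisi--Zhang (KPZ) class. On $\Z$ with translation invariant rates, the extremal stationary distributions are known. This is due to Liggett \cite{Lig76} for nearest-neighbor jumps (ASEP), and to Bramson, Liggett and Mountford \cite{BLM} for general jumps with positive mean.

This paper concerns the process on the half-line $\N=\{1,2,\dots\}$, where a reservoir injects and removes particles near the origin. Liggett \cite{Lig75,Lig77} constructed a one-parameter family of stationary distributions for this system and found the phase diagram that governs convergence to them. Most of these distributions are not product measures. To our knowledge it has remained open whether there are any others, even for totally asymmetric nearest-neighbor jumps. We show that there are none, as a case of a theorem that needs neither homogeneous rates nor nearest-neighbor jumps.

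\subsection{Highlights of main results}
\begin{enumerate}[label=(\arabic*)]
\item Theorem \ref{thm:gen} shows that, in any finite-range environment, two extremal stationary distributions with the same flux are equal. Those with different fluxes are ordered, and the denser one carries the smaller flux.
\item The same theorem gives a one force--one solution principle. Each extremal stationary process is a function of the past of the clocks.
\item Theorem \ref{thm:hom} treats a homogeneous bulk with positive drift and an arbitrary reservoir. There is a critical density $\rho_c\ge 1/2$. The extremal distributions are one for each density $\rho>\rho_c$ at infinity, together with a minimal one whose density at infinity is $1-\rho_c$. Example \ref{ex:main} computes $\rho_c$ for ASEP.
\item Theorem \ref{thm:hom} also identifies the limit of finite open systems near their left end. It shows that every initial configuration with a density synchronizes, in time average, with one of the stationary processes.
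\item Theorem \ref{thm:line} shows that on $\Z$, again in any finite-range environment, extremal distributions with the same flux are ordered.
\end{enumerate}

\subsection{Background: stationary states in a half-space}
Much is known about the individual stationary measures of the half-line ASEP. Matrix product and combinatorial descriptions appear in \cite{Gro,SW}, limits of the open ASEP near a boundary are studied in \cite{Yang}, and multispecies measures are studied in \cite{BT}. Stationary measures for other half-space models were constructed by Barraquand and Corwin \cite{BC}, who conjectured that their families are complete. Joint versions appear in \cite{DZ}.

The closest result to ours is due to Das, Sorensen and Yang \cite{DSY}. They proved completeness, and a one force--one solution principle, for half-space geometric last-passage percolation. That model is exactly solvable and has geodesics. A partially asymmetric exclusion process has no exact last-passage representation, and with longer jumps or inhomogeneous rates it is not known to be solvable.

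For inhomogeneous nearest-neighbor rates, Liggett \cite{Lig76} treated the half-line without a reservoir. Chayes and Liggett \cite{CL} classified the stationary distributions on $\Z$ with zero flux. In both cases the measures are reversible. Our results concern measures that carry a current.

\subsection{Methods}
Our treatment of thin strips and of the flat region is modeled on the work of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS} on the inhomogeneous corner growth model. They identify the Busemann function of a flat segment of the limit shape by a squeeze. On one side are Busemann functions of thin rectangles, whose edge is read as the boundary of a stationary model. On the other side are those of the strictly concave region. The two limits are ordered and have the same marginals, so they agree.

Here stationary processes play the role of Busemann functions, and the density at infinity plays the role of the direction. Thin rectangles become the finite systems on $\{1,\dots,n\}$. We make their right edge the boundary of a stationary Bernoulli system, which gives an inequality that survives as $n\to\infty$. The flat segment is the range of densities $[0,\rho_c]$. All of these select one process, which is squeezed between the thin strips and the processes of density $\rho>\rho_c$.

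Two inputs of \cite{EJS} are unavailable: explicit marginals, and the ordering that comes from crossing of geodesics. The flux replaces the first. The second is replaced by Proposition \ref{prop:key}, which says that an ergodic coupled pair cannot transport discrepancies of both signs to or from infinity.

The proof of that proposition has several antecedents. For nearest-neighbor jumps it is close to the count of sign changes in \cite{Lig76,CL}. Mountford and Prabhakar \cite{MP} derived a contradiction from surviving discrepancies that alternate with positive density. The control of longer jumps through the risk of annihilation is in the spirit of \cite{BM02,BLM}. The inequality \eqref{eq:out} is a microscopic boundary entropy condition, as in \cite{Lig77,Bah}.

\subsection{Extensions and applications}
Theorem \ref{thm:gen} also classifies the stationary distributions of multi-class systems; see Example \ref{ex:main}(3). Three questions are not answered here. In a general environment we show that the set of extremal fluxes is compact, but not that it is an interval. Convergence from a general initial configuration is proved only in time average. Finally, our argument uses the finite range of the jumps.

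\subsection{Organization of the paper}
Section \ref{sec:model} defines the process and Section \ref{sec:res} states the results. Section \ref{sec:disc} proves the key proposition on discrepancies. Section \ref{sec:gen} treats general environments and Section \ref{sec:hom} a homogeneous bulk.

\subsection{Notation and conventions}
We write $[n]=\{1,\dots,n\}$. Configurations are ordered sitewise and measures stochastically. The Bernoulli product measure of density $\rho$, on $\Z$ or on a subset of $\Z$, is $\pi_\rho$. The shift is $(\tau_x\eta)(y)=\eta(x+y)$. Convergence of measures means convergence of the marginals on every finite set of sites.

\section{Exclusion with a reservoir}\label{sec:model}

\subsection{Rates and flux}
Let $p(x,y)\ge0$ be jump rates for distinct $x,y\in\N$. Let $\alpha(x)\ge0$ and $\gamma(x)\ge0$ be injection and removal rates. The generator acts on cylinder functions on $\{0,1\}^\N$ by
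\begin{align*}
Lg(\eta)={}&\sum_{x,y}p(x,y)\eta(x)(1-\eta(y))\,[g(\eta^{x,y})-g(\eta)]\\
&+\sum_x\big[\alpha(x)(1-\eta(x))+\gamma(x)\eta(x)\big]\,[g(\eta^x)-g(\eta)].
\end{align*}
Here $\eta^{x,y}$ exchanges the values at $x$ and $y$, and $\eta^x$ flips the value at $x$. Given $\delta>0$, a \emph{chain} from $x$ to $y$ is a sequence $x=x_0,\dots,x_k=y$ with $p(x_{i-1},x_i)\ge\delta$ for all $i$. Its length is $k$.

\begin{condition}\label{cond:gen}
There are $R\in\N$ and $\delta>0$ with the following properties.
\begin{enumerate}
\item All rates are at most $1/\delta$. Also $p(x,y)=0$ if $|x-y|>R$, and $\alpha(x)=\gamma(x)=0$ if $x>R$.
\item Either $\alpha(1)>0$ and for every $x$ there is a chain of length at most $R$ from $x$ to $x+1$, or $\gamma(1)>0$ and for every $x$ there is such a chain from $x+1$ to $x$.
\end{enumerate}
\end{condition}

Exchanging particles and holes transposes $p$ and swaps $\alpha$ with $\gamma$. It preserves Condition \ref{cond:gen} and interchanges the two alternatives in (b).

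Let $\Ie$ be the set of extremal stationary distributions. The \emph{flux} of a stationary $\nu$ is
\begin{equation}\label{eq:flux}
j(\nu)=\sum_{u\le x<v}\int\big[p(u,v)\eta(u)(1-\eta(v))-p(v,u)\eta(v)(1-\eta(u))\big]\,d\nu .
\end{equation}
By stationarity this does not depend on $x\ge R$. The same formula defines the flux of a process on $\Z$.

\subsection{Graphical construction}
Attach to each rate an independent Poisson clock on the time axis $\R$. When clock $(x,y)$ rings, a particle at $x$ moves to $y$ if $y$ is empty. An injection clock sets its site to $1$, and a removal clock sets its site to $0$. Processes driven by the same clocks keep their order.

A standard count of paths gives a \emph{finite speed of propagation}. There is $C_0$ such that, for each $x$, almost surely for all large $T$, no time-ordered succession of rings in $[0,T]$ or in $[-T,0]$ links a site at most $x$ with a site beyond $x+C_0T$, in either direction.

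A \emph{stationary solution} is a process $(\eta_t)_{t\in\R}$ that follows the clocks, is jointly stationary with them, and is such that the clocks after any time $t$ are independent of the process and the clocks up to time $t$. Every stationary distribution is the one-time law of a stationary solution, by Kolmogorov's extension theorem.

We use the following standard facts, for single processes and for coupled pairs. See \cite{Lig85,Lig99} for the first two and \cite{Set} for the third.
\begin{enumerate}[label=(S\arabic*)]
\item Limit points of time-averaged laws are stationary. So are limits of stationary distributions of systems whose rates eventually agree, on each finite set, with those of the limiting system.
\item Every stationary distribution is a unique mixture of extremal ones, and it is extremal if and only if the stationary process is ergodic in time. Hence the marginals of an extremal distribution of a pair are extremal. Two stationary distributions always have a stationary coupling. If a marginal of the coupling is extremal, then almost every extremal component of the coupling has that same marginal.
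\item On $\Z$, if the rates are translation invariant, have finite range, and the possible jumps generate the group $\Z$, then each $\pi_\rho$ is an extremal stationary distribution.
\end{enumerate}

\subsection{Thin strips}
Let $n\ge R$ and $\rho\in[0,1]$. The \emph{$(n,\rho)$-strip} is the following process on $[n]$. Clocks within $[n]$ act as before. When a clock linking $x\le n$ with $y>n$ rings, site $y$ is declared occupied with probability $\rho$, independently of everything else, and $x$ is updated accordingly. Using uniform variables for these decisions, the strips can be coupled monotonically in $\rho$.

Let $\underline\eta^n_t$ be the increasing limit, as $s\to-\infty$, of the $(n,0)$-strip started empty at time $s$. Let $\overline\eta^n_t$ be the decreasing limit of the $(n,1)$-strip started full.

\begin{lemma}\label{lem:thin}
The monotone limits $\eta^{\mn}=\lim_n\underline\eta^n$ and $\eta^{\mx}=\lim_n\overline\eta^n$ are stationary solutions. Their laws $\nu_{\mn},\nu_{\mx}$ belong to $\Ie$, and $\nu_{\mn}\le\nu\le\nu_{\mx}$ for every stationary $\nu$.
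\end{lemma}

\begin{proof}
Extend the $(n,0)$-strip by zeros. Started empty at time $s$, it increases as $s$ decreases. It also increases with $n$, and by finite speed its limit in $n$ is the half-line process started empty at time $s$. Exchanging the two suprema shows that $\eta^{\mn}$ is the limit of the latter as $s\to-\infty$.

Thus $\eta^{\mn}$ is a stationary solution that lies below every other. It is a shift-covariant function of the clocks, so it is ergodic and $\nu_{\mn}\in\Ie$. The argument for $\eta^{\mx}$ is symmetric.
\end{proof}

\section{Results}\label{sec:res}

\subsection{General environments}

\begin{theorem}\label{thm:gen}
Assume Condition \ref{cond:gen}.
\begin{enumerate}
\item {\rm(Uniqueness).} If $\nu,\nu'\in\Ie$ and $j(\nu)=j(\nu')$, then $\nu=\nu'$.
\item {\rm(One force--one solution).} For each $\nu\in\Ie$ there is a stationary solution $\eta^\nu$ with law $\nu$ such that $\eta^\nu_t$ is a function of the clocks up to time $t$. Every stationary solution with law $\nu$ equals $\eta^\nu$ almost surely.
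\item {\rm(Monotonicity).} If $\nu,\nu'\in\Ie$ and $j(\nu)>j(\nu')$, then $\eta^\nu\le\eta^{\nu'}$ almost surely.
\item {\rm(Continuity).} The set $j(\Ie)$ is compact. If $\nu_k,\nu\in\Ie$ and $j(\nu_k)\to j(\nu)$ monotonically, then $\eta^{\nu_k}_t\to\eta^\nu_t$ sitewise almost surely.
\item {\rm(Thin strips).} The largest and smallest fluxes are $j(\nu_{\mn})$ and $j(\nu_{\mx})$, respectively.
\end{enumerate}
\end{theorem}

\subsection{Homogeneous bulk}

\begin{condition}\label{cond:hom}
There are $K\ge R$ and a function $p_\infty$ on $\Z$ such that $p(x,y)=p_\infty(y-x)$ whenever $\max(x,y)>K$.
\end{condition}

Under this condition, set
\[
m=\sum_z z\,p_\infty(z)\qquad\text{and}\qquad f(\rho)=m\rho(1-\rho).
\]
Thus $f(\rho)$ is the flux of $\pi_\rho$ for the process on $\Z$ with rates $p_\infty$. The case $m<0$ reduces to $m>0$ by exchanging particles and holes.

\begin{theorem}\label{thm:hom}
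Assume Conditions \ref{cond:gen} and \ref{cond:hom}. If $m=0$, there is exactly one stationary distribution. If $m>0$, there is $\rho_c\in[1/2,1]$ such that the following hold.
\begin{enumerate}
\item {\rm(Classification).} $\Ie=\{\nu_{\mn}\}\cup\{\nu_\rho:\rho_c<\rho\le1\}$, where
\begin{align*}
j(\nu_{\mn})&=f(\rho_c), & \lim_{x\to\infty}\tau_x\nu_{\mn}&=\pi_{1-\rho_c},\\
j(\nu_\rho)&=f(\rho), & \lim_{x\to\infty}\tau_x\nu_\rho&=\pi_\rho .
\end{align*}
\end{enumerate}
Set $\nu_\rho=\nu_{\mn}$ for $\rho\in[0,\rho_c]$, and write $\eta^\rho=\eta^{\nu_\rho}$.
\begin{enumerate}[resume]
\item {\rm(Flat region).} If $\rho_k\downarrow\rho_c$, then $\lim_k\eta^{\rho_k}_t=\lim_n\underline\eta^n_t$ almost surely.
\item {\rm(Strip limits).} Let $\rho\in[0,1]$, and let $\nu_{n,\rho}$ be any stationary distribution of the $(n,\rho)$-strip. Then $\nu_{n,\rho}\to\nu_\rho$ as $n\to\infty$.
\item {\rm(Synchronization).} Let $\eta_0$ be a configuration with $n^{-1}\sum_{x\in[n]}\eta_0(x)\to\rho$, and let $\eta_t$ follow the clocks from $\eta_0$. Then, for every $x$,
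\[
\lim_{T\to\infty}\frac1T\int_0^T\bfP\big(\eta_t(x)\ne\eta^\rho_t(x)\big)\,dt=0 .
\]
\end{enumerate}
\end{theorem}

Suppose $\rho_c>1/2$. The densities $1-\rho_c$ and $\rho_c$ then have the same flux, so a shock between them has zero speed. Part (a) shows that no reservoir can pin this shock: no stationary distribution looks like $\pi_{\rho_c}$ at infinity.

\begin{example}\label{ex:main}
The claims below are verified in Section \ref{sec:ex}.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Half-line ASEP.} Let $p(x,x+1)=1$ and $p(x+1,x)=q\in[0,1)$. Inject at site $1$ at rate $\alpha>0$, and remove there at rate $\gamma\ge0$. If $\alpha-\gamma\le(1-q)/2$, let $\lambda$ be the root in $(0,1/2]$ of
\begin{equation}\label{eq:lam}
\alpha(1-\lambda)-\gamma\lambda=(1-q)\lambda(1-\lambda).
\end{equation}
Then $\nu_{\mn}=\pi_\lambda$ and $\rho_c=1-\lambda$. If $\alpha-\gamma>(1-q)/2$, then $\rho_c=1/2$.
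\item \emph{Bernoulli reservoirs.} Let $p_\infty$ have finite range and $m>0$, and suppose $1$ is a sum of possible jumps. Treat the sites $y\le0$ as a reservoir of density $\lambda\in(0,1]$, as in \cite{Lig77}. That is, take $p(x,y)=p_\infty(y-x)$ and
\[
\alpha(x)=\lambda\sum_{y\le0}p_\infty(x-y),\qquad \gamma(x)=(1-\lambda)\sum_{y\le0}p_\infty(y-x).
\]
Then $\rho_c=\max(1-\lambda,1/2)$.
\item \emph{Several classes.} Under Condition \ref{cond:gen}, consider $k$ nested configurations driven by the same clocks. This is the $k$-class process in which injection places a first-class particle on the site and removal empties it. Its extremal stationary distributions are exactly the laws of $(\eta_0^{\nu^1},\dots,\eta_0^{\nu^k})$ with $\nu^i\in\Ie$ and $j(\nu^1)\ge\dots\ge j(\nu^k)$.
\end{enumerate}
\end{example}

\subsection{The full line}

\begin{theorem}\label{thm:line}
Consider an exclusion process on $\Z$ without reservoirs whose rates are bounded and have finite range. Suppose that, for some $\delta>0$, there are chains of bounded length from $x$ to $x+1$ for all $x$, or from $x+1$ to $x$ for all $x$. Then any two extremal stationary distributions with the same flux are stochastically ordered. Moreover, the conclusion of Theorem \ref{thm:gen}{\rm(b)} holds.
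\end{theorem}

\section{Discrepancies}\label{sec:disc}

Let $\eta$ and $\xi$ be exclusion processes, each on $\N$ or on $\Z$, with range at most $R$ and rates at most $1/\delta$. We say that they are \emph{coupled beyond $K$}, where $K\ge R$, if two requirements hold. First, every clock that involves a site larger than $K$ is a jump clock used by both processes. Second, chains of length at most $R$ join $x$ and $x+1$ for all large $x$, in one fixed direction. The remaining clocks may be shared or independent. Throughout this section, $\Lambda$ is a stationary distribution of such a pair.

\subsection{Fluxes of discrepancies}
Give site $x$ the state $+$ if $\eta(x)>\xi(x)$ and the state $-$ if $\eta(x)<\xi(x)$. These are the \emph{discrepancies}. Otherwise give $x$ the common value $0$ or $1$. A shared clock $(u,v)$ changes the states at $(u,v)$ only in the following cases:
\begin{equation}\label{eq:rules}
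(1,0)\to(0,1),\quad (\pm,0)\to(0,\pm),\quad (1,\pm)\to(\pm,1),\quad (\pm,\mp)\to(0,1).
\end{equation}
In the second and third cases a discrepancy jumps. In the last case two discrepancies \emph{annihilate}, and we regard each as destroyed where it stands. So discrepancies have well-defined trajectories beyond $K$, and none is created there.

Under $\Lambda$, define the following quantities.
\begin{itemize}
\item $F^\pm_x$, for $x\ge K$, is the mean net rate at which $\pm$ discrepancies jump from $(-\infty,x]$ to $(x,\infty)$. It is the integral of a cylinder function, and it is bounded uniformly in $x$.
\item $a^\pm_x$ is the mean rate at which a $\pm$ discrepancy is destroyed at $x$.
\item $b_x(M)$ is the probability that $[x,x+M]$ contains discrepancies of both signs.
\end{itemize}

\begin{lemma}\label{lem:bal}
The following statements hold.
\begin{enumerate}
\item $F^\pm_{x-1}-F^\pm_x=a^\pm_x$ for $x>K$. Hence $\sum_{x>K}a_x^\pm<\infty$, and the limits $F^\pm=F^\pm(\Lambda)=\lim_{x\to\infty}F_x^\pm$ exist.
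\item If $\nu$ and $\nu'$ are the laws of $\eta$ and $\xi$, then $F^+-F^-=j(\nu)-j(\nu')$.
\item For each $M$ there is $C_M$ such that, for all large $x$,
\begin{equation}\label{eq:fe}
b_x(M)\le C_M\sum_{|y-x|\le M+R^2M}a^+_y .
\end{equation}
In particular, $\sum_{x>K}b_x(M)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity in (a) expresses the stationarity of the probability of a $\pm$ at $x$. The rest of (a) follows because $F^\pm_x$ is bounded.

By \eqref{eq:rules}, the difference between $F_x^+-F_x^-$ and $j(\nu)-j(\nu')$ comes only from annihilations across the cut at $x$. Their rate tends to zero by (a). This gives (b).

For (c), suppose two opposite discrepancies lie in $[x,x+M]$ at time $0$. Concatenating chains and erasing loops gives a self-avoiding chain $x_0,\dots,x_k$ from one of them to the other, with $k\le RM$. A \emph{sweep} is the sequence of rings $(x_0,x_1),\dots,(x_{k-1},x_k)$, in this order. Consider the event that during $[0,1]$ there are $k$ successive sweeps and no other ring involves a site of the chain. Its conditional probability is at least a constant $c_M>0$.

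On this event, the particles that each configuration has on the chain end up packed at its far end. The two configurations are then ordered on the chain. No discrepancy has left the chain, so an annihilation has taken place on it. The right-hand sum in \eqref{eq:fe} bounds the expected number of such annihilations in $[0,1]$, which proves \eqref{eq:fe}.
\end{proof}

If both processes live on $\Z$, share all clocks, and have chains at every site, then the identity in (a) and the bound \eqref{eq:fe} hold for all $x\in\Z$, with the same proofs.

\subsection{Only one sign is transported}

\begin{proposition}\label{prop:key}
If $\Lambda$ is extremal, then $F^+(\Lambda)\,F^-(\Lambda)=0$.
\end{proposition}

\begin{proof}
Run the stationary pair for all $t\in\R$. It is ergodic by (S2). Suppose that $F^+\ne0$ and $F^-\ne0$.

We use the mass transport principle for point processes on the time axis. It says that if points of two jointly stationary processes are linked by a shift-covariant rule, then the mean number of links per unit time is the same when counted from either process.

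\smallskip
\noindent\underline{Step 1: collisions.} Call a transition of the pair a \emph{collision at $u$} if it changes the state of $u$ and, just before it, $[u-R,u+R]$ contains discrepancies of both signs. The collision \emph{touches} every discrepancy in this window, so it touches at most $2R+1$ of them.

For large $u$, the rate $c_u$ of collisions at $u$ is at most $(4R/\delta)\,b_{u-R}(2R)$. This is summable by Lemma \ref{lem:bal}(c). We can therefore fix $x>K+2R$ so large that
\begin{equation}\label{eq:choice}
\sum_{u>x}(a_u^++a_u^-)+(2R+1)\sum_{u>x-R}c_u<\min\big(|F_x^+|,|F_x^-|\big).
\end{equation}

\smallskip
\noindent\underline{Step 2: clean rays.} A \emph{stay} is a maximal time interval that a given discrepancy spends in $(x,\infty)$. A stay begins with a jump across the cut at $x$, or else it extends to time $-\infty$. It ends with a jump across the cut, or with an annihilation, or never.

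An \emph{outgoing ray} is a stay that begins with a jump and never ends. An \emph{incoming ray} is a stay that extends to time $-\infty$ and ends with a jump. Each ray has one \emph{crossing time}, the time of that jump.

Fix a sign. Let $o$ and $i$ be the intensities of the crossing times of outgoing and incoming rays of that sign. Stays that both begin and end with a jump contribute nothing to the net flux, by mass transport. Hence
\[
F_x^\pm=o-i+d,
\]
where $d$ is the intensity of stays that begin with a jump and end by annihilation. Since $0\le d\le\sum_{u>x}a_u^\pm$, we get
\[
o+i\ge|F_x^\pm|-\sum_{u>x}a_u^\pm .
\]

Call a ray \emph{dirty} if its discrepancy is touched by a collision at some $u>x-R$ while being on that ray just before the collision. Otherwise call it \emph{clean}. By mass transport, dirty rays have intensity at most $(2R+1)\sum_{u>x-R}c_u$. By \eqref{eq:choice}, for each sign, either the clean outgoing rays or the clean incoming rays have positive intensity.

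\smallskip
\noindent\underline{Step 3: clean rays keep their order.} Suppose a discrepancy jumps from $u$ over a discrepancy of the opposite sign, and that one of the two is on a ray just before the jump. Then $u>x-R$, and the jump is a collision at $u$ that touches both. So that ray is dirty. For two clean rays of opposite signs, this has two consequences.
\begin{enumerate}[label=(\roman*)]
\item Their order does not change while both are present.
\item If one has its crossing time while the other is present, then the crossing one is on the left. This refers to the instant after the jump for an outgoing ray, and to the instant before it for an incoming ray.
\end{enumerate}

\smallskip
\noindent\underline{Step 4: the contradiction.} By Step 2, one of the following three cases occurs.

\emph{One sign has clean outgoing rays and the other has clean incoming rays.} By ergodicity, we can pick an outgoing ray with crossing time $s$ and an incoming ray of the other sign with crossing time $t>s$. Both are present during $(s,t)$. By (ii), the outgoing ray is on the left just after $s$, and the incoming ray is on the left just before $t$. This contradicts (i).

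\emph{Both signs have clean incoming rays.} Choose $S$ so that, with positive probability, an interval of length $S$ contains crossing times of such rays of both signs. By the ergodic theorem there is $c>0$ such that, almost surely for all large $T$, the interval $(0,T]$ contains at least $cT$ disjoint intervals of this kind. Choose one ray from each, with alternating signs.

All the chosen rays are present at time $0$. Consecutive ones have opposite signs, so by (i) and (ii) their positions at time $0$ increase with their crossing times. By finite speed these positions lie in $(x,x+C_0T]$. Hence at least $cT/2-1$ consecutive pairs are within distance $M=\lceil 2C_0/c\rceil$.

Letting $T\to\infty$, we see that at time $0$ infinitely many of the windows $[y,y+M]$, $y>x$, contain discrepancies of both signs. This contradicts $\sum_y b_y(M)<\infty$ and the Borel--Cantelli lemma.

\emph{Both signs have clean outgoing rays.} Choose at least $cT$ of them, with alternating signs and crossing times in $[-T,0)$. They are all present at time $0$. By (i) and (ii) their positions then decrease with their crossing times, and by finite speed they lie in $(x,x+C_0T]$. The same contradiction follows.
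\end{proof}

\section{General environments}\label{sec:gen}

First let $\eta$ and $\xi$ be two copies of the half-line process that share all clocks. They are coupled beyond $R$.

\begin{lemma}\label{lem:order}
Assume Condition \ref{cond:gen}. Let $\Lambda$ be an extremal stationary distribution of this pair, with marginals $\nu$ and $\nu'$. If $j(\nu)\ge j(\nu')$, then $\eta\le\xi$ holds $\Lambda$-almost surely.
\end{lemma}

\begin{proof}
A shared reservoir clock destroys any discrepancy at its site and never creates one. Let $\ell^\pm$ be the total rate at which $\pm$ discrepancies are destroyed, by annihilation or by the reservoir. The expected number of $\pm$ discrepancies in $[x]$ is constant in time, so $-F_x^\pm$ is their rate of destruction in $[x]$. Thus $F^\pm=-\ell^\pm$.

Proposition \ref{prop:key} gives $\ell^+\ell^-=0$. Lemma \ref{lem:bal}(b) gives $\ell^--\ell^+=j(\nu)-j(\nu')\ge0$. Therefore $\ell^+=0$.

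It remains to show that $\ell^+=0$ rules out $+$ discrepancies. Suppose the first alternative of Condition \ref{cond:gen}(b) holds and there is a $+$ at $y$. Take a self-avoiding chain $1=x_0,\dots,x_k=y$. With positive probability, the rings that involve this chain during $[0,1]$ consist of exactly $k+1$ rounds, each an injection at $1$ followed by a sweep.

After $i$ rounds the last $i$ sites of the chain are occupied in both configurations. After all rounds the chain therefore carries no discrepancy. Since the $+$ could not leave the chain, it has been destroyed. So a positive probability of a $+$ at $y$ would force $\ell^+>0$. Under the second alternative, apply the same argument to the holes.
\end{proof}

By symmetry, if $j(\nu)=j(\nu')$ in Lemma \ref{lem:order}, then $\Lambda$ is concentrated on $\{\eta=\xi\}$. Together with (S2) this gives:
\begin{equation}\label{eq:diag}
\begin{gathered}
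\text{if $\nu,\nu'\in\Ie$ have equal flux, then every stationary coupling}\\
\text{of $\nu$ and $\nu'$ is concentrated on $\{\eta=\xi\}$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Part (a) follows from \eqref{eq:diag}, since a stationary coupling exists.

For (b) we use the Yamada--Watanabe device. Take two stationary solutions with law $\nu$, and realize them so that they are conditionally independent given the clocks. The conditional law of either solution at time $t$, given all clocks, depends only on the clocks up to time $t$. So the pair at time $t$ is independent of the later clocks. The pair is also jointly stationary with the clocks. Its law at time $0$ is therefore a stationary coupling of $\nu$ with itself, and the two solutions agree by \eqref{eq:diag}.

Applied to two copies of one solution, this shows that its conditional law given the clocks is a point mass. So $\eta_t$ is a function of the clocks up to time $t$. Applied to two different solutions, it shows that the function is the same for both.

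For (c), the pair $(\eta^\nu,\eta^{\nu'})$ is a shift-covariant function of the clocks. It is therefore ergodic, and Lemma \ref{lem:order} applies to its law.

For (d), suppose $j(\nu_k)$ is monotone. It is bounded, so it converges. By (a) and (c), $\eta^{\nu_k}$ converges monotonically almost surely. By finite speed the limit follows the clocks. It is a covariant function of their past, so it is an ergodic stationary solution. Its law lies in $\Ie$ and has flux $\lim_kj(\nu_k)$, by \eqref{eq:flux}. This law is identified by (a), and the limit process by (b). Every real sequence has a monotone subsequence, so $j(\Ie)$ is compact.

Part (e) follows from (c) and Lemma \ref{lem:thin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $\Lambda$ be an extremal stationary coupling of two extremal distributions with equal flux. By Lemma \ref{lem:bal}(b) and Proposition \ref{prop:key}, $F^+=F^-$ and $F^+F^-=0$. So $F^\pm_x\to0$ as $x\to\infty$. Reflecting space shows that $F^\pm_x\to0$ as $x\to-\infty$ as well.

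Summing the identity in Lemma \ref{lem:bal}(a) over $\Z$ now gives $a_x^\pm=0$ for all $x$. By \eqref{eq:fe}, $b_x(M)=0$ for all $x$ and $M$. Thus $\eta$ and $\xi$ are almost surely ordered. The sets $\{\eta\le\xi\}$ and $\{\eta\ge\xi\}$ are preserved by the dynamics, so one of them has full measure.

If the two marginals are equal, an ordered coupling is concentrated on $\{\eta=\xi\}$. By (S2) the same is true of every stationary coupling of an extremal distribution with itself. This is all that the proof of Theorem \ref{thm:gen}(b) used.
\end{proof}

\section{Homogeneous bulk}\label{sec:hom}

Assume Conditions \ref{cond:gen} and \ref{cond:hom}. In this section $\eta$ is the half-line process and $\xi$ is the process on $\Z$ with rates $p_\infty$. They are coupled beyond $K$. Condition \ref{cond:gen}(b) at large $x$ shows that $1$ or $-1$ is a sum of possible jumps of $p_\infty$, so (S3) applies.

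\subsection{Density at infinity}

\begin{lemma}\label{lem:dens}
Let $\nu\in\Ie$. If $m=0$, then $j(\nu)=0$. If $m>0$, there is $r=r(\nu)\in[0,1]$ such that $\tau_x\nu\to\pi_r$ and $j(\nu)=f(r)$. In that case, every stationary coupling $\Lambda$ of $\nu$ and $\pi_\rho$ satisfies
\begin{equation}\label{eq:Fr}
F^+(\Lambda)=\one_{\{r>\rho\}}\big(f(r)-f(\rho)\big),\qquad F^-(\Lambda)=\one_{\{r<\rho\}}\big(f(\rho)-f(r)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be a limit of $\tau_x\nu$ along a sequence $x\to\infty$. By (S1) it is stationary on $\Z$. Fix $\rho$ and a stationary coupling $\Lambda$ of $\nu$ and $\pi_\rho$. Along a subsequence, $\tau_x\Lambda$ converges to a stationary coupling $\bar\Lambda$ of $\mu$ and $\pi_\rho$ on $\Z$.

Since $b_x(M)\to0$ for every $M$, the measure $\bar\Lambda$ is concentrated on ordered pairs. So almost every extremal component of $\bar\Lambda$ is concentrated on $\{\eta\le\xi\}$ or on $\{\eta\ge\xi\}$. By (S2) and (S3), its second marginal is $\pi_\rho$. The first marginals of these components form the extremal decomposition of $\mu$.

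It follows that almost every extremal component $\mu'$ of $\mu$ is comparable with $\pi_\rho$ for all rational $\rho$. Let $r=\sup\{\rho\in\mathbb Q\cap[0,1]:\pi_\rho\le\mu'\}$. Squeezing from both sides gives $\mu'=\pi_r$. Hence
\[
\mu=\int\pi_r\,\kappa(dr)\qquad\text{and}\qquad j(\nu)=\int f\,d\kappa
\]
for a probability measure $\kappa$ on $[0,1]$ that is determined by $\mu$. This proves the claim for $m=0$.

Return to an arbitrary $\rho$ and $\Lambda$. In a component of $\bar\Lambda$ whose first marginal is $\pi_r$ with $r>\rho$, all discrepancies are $+$, and their flux is $f(r)-f(\rho)$. The case $r<\rho$ is symmetric. If $r=\rho$, there are no discrepancies. Since $F_x^\pm$ is the integral of a fixed cylinder function under $\tau_x\Lambda$ for large $x$,
\begin{equation}\label{eq:Fk}
F^+(\Lambda)=\int_{r>\rho}\big(f(r)-f(\rho)\big)\,\kappa(dr),\qquad F^-(\Lambda)=\int_{r<\rho}\big(f(\rho)-f(r)\big)\,\kappa(dr).
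\end{equation}

Now let $m>0$. For each $\rho$ we may take $\Lambda$ extremal. Proposition \ref{prop:key} then shows that one of the two integrals in \eqref{eq:Fk} vanishes.

Taking $\rho=1/2$ shows that $\kappa$ is carried by $[0,1/2]$ or by $[1/2,1]$. On that half $f$ is strictly monotone. If the support of $\kappa$ contained two points, both integrals would be nonzero for $\rho$ strictly between them. So $\kappa$ is a point mass at some $r$.

The equation $f(r)=j(\nu)$ determines $r$ up to the reflection $r\mapsto1-r$. Fix one coupling $\Lambda$ with $\rho=1/2$. By \eqref{eq:Fk}, $r>1/2$ exactly when $F^+(\Lambda)\ne0$. So $r$ does not depend on the chosen sequence, and $\tau_x\nu\to\pi_r$. Now \eqref{eq:Fk} becomes \eqref{eq:Fr}.
\end{proof}

If $m=0$, Lemma \ref{lem:dens} and Theorem \ref{thm:gen}(a) show that $\Ie$ is a single point. This proves the first claim of Theorem \ref{thm:hom}. From now on $m>0$.

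\subsection{The edge of the strip as a stationary boundary}
Call a stationary distribution $\Lambda$ of the pair \emph{$\rho$-outgoing} if its second marginal is $\pi_\rho$ and
\begin{equation}\label{eq:out}
F^+(\Lambda)\ge0\qquad\text{and}\qquad F^-(\Lambda)\ge0 .
\end{equation}

\begin{lemma}\label{lem:strip}
Every limit point of $\nu_{n,\rho}$ as $n\to\infty$ is the first marginal of a $\rho$-outgoing distribution.
\end{lemma}

\begin{proof}
Let $n>K+2R$. Let $\xi^n$ be the process on $\Z\cap(-\infty,n]$ with rates $p_\infty$ and the same right boundary as the $(n,\rho)$-strip. Its generator is obtained from the generator on $\Z$ by averaging the sites beyond $n$ under $\pi_\rho$. Hence $\pi_\rho$ is stationary for $\xi^n$.

Couple $\xi^n$ with the strip by sharing all clocks that involve a site beyond $K$, together with the decisions at the right boundary. Let $\Lambda_n$ be a stationary coupling of $\nu_{n,\rho}$ and $\pi_\rho$.

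No discrepancy is created in $(K,n]$. So, for $K\le x\le n-R$, the flux $F_x^\pm(\Lambda_n)$ equals the rate of destruction of $\pm$ discrepancies in $(x,n]$, which is nonnegative. By (S1), any limit point $\Lambda$ of $\Lambda_n$ is stationary for the pair $(\eta,\xi)$. It satisfies $F_x^\pm(\Lambda)\ge0$ for every $x\ge K$. Letting $x\to\infty$ gives \eqref{eq:out}.
\end{proof}

\begin{lemma}\label{lem:select}
Let $\rho_c=1-r(\nu_{\mn})$. The following statements hold.
\begin{enumerate}
\item $\rho_c\ge1/2$, and $r(\nu)>\rho_c$ for every $\nu\in\Ie$ other than $\nu_{\mn}$.
\item Let $\Lambda$ be $\rho$-outgoing, with $\rho\ge1/2$. If $\rho\le\rho_c$, its first marginal is $\nu_{\mn}$. If $\rho>\rho_c$, its first marginal is the unique $\nu\in\Ie$ with $r(\nu)=\rho$. In particular, such a $\nu$ exists.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $r$ is injective on $\Ie$, because $j=f\circ r$ is injective.

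Let $\Lambda$ be $\rho$-outgoing with $\rho\ge1/2$. Decompose it into extremal components, and let $\kappa$ be the distribution of $r(\nu)$ over their first marginals $\nu$. By bounded convergence, \eqref{eq:Fr} and \eqref{eq:out},
\begin{equation}\label{eq:two}
\int_{r>\rho}\big(f(r)-f(\rho)\big)\,\kappa(dr)\ge0,\qquad \int_{r<\rho}\big(f(\rho)-f(r)\big)\,\kappa(dr)\ge0 .
\end{equation}
The first integrand is strictly negative, so
\begin{equation}\label{eq:upper}
\kappa\big((\rho,1]\big)=0 .
\end{equation}

By Lemma \ref{lem:strip}, a $\rho$-outgoing distribution exists for every $\rho$. Taking $\rho=1/2$ in \eqref{eq:upper} gives some $\nu\in\Ie$ with $r(\nu)\le1/2$. Since $\nu_{\mn}\le\nu$, we get $r(\nu_{\mn})\le1/2$, that is, $\rho_c\ge1/2$.

Now let $\nu\in\Ie$ differ from $\nu_{\mn}$. Then $r(\nu)\ge1-\rho_c$ by Lemma \ref{lem:thin}. Also $f(r(\nu))<f(1-\rho_c)$ by Theorem \ref{thm:gen}(a) and (e). Together these force $r(\nu)>\rho_c$, which proves (a).

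By (a), $\kappa$ is carried by $\{1-\rho_c\}\cup(\rho_c,1]$. If $\rho\le\rho_c$, then \eqref{eq:upper} leaves only the point $1-\rho_c$. If $\rho>\rho_c$, then $f(r)>f(\rho)$ for every $r<\rho$ in this set. The second inequality in \eqref{eq:two} then gives $\kappa([0,\rho))=0$, so $\kappa$ is the point mass at $\rho$. Injectivity of $r$ completes the proof of (b).
\end{proof}

\subsection{Classification and limits}
Part (d) of Theorem \ref{thm:hom}, and only that part, uses the following theorem of Bahadoran and Mountford \cite{BaM}.

\smallskip
\emph{Let $p_\infty$ have finite range and nonzero mean, and suppose that for every $z\neq0$ either $z$ or $-z$ is a sum of possible jumps. If $\xi_0\in\{0,1\}^\Z$ satisfies $n^{-1}\sum_{x\in[n]}\xi_0(\pm x)\to\rho$ for both signs, then the law of $\xi_t$ converges to $\pi_\rho$.}

\begin{proof}[Proof of Theorem \ref{thm:hom} for $m>0$]
Part (a) is contained in Lemmas \ref{lem:dens} and \ref{lem:select}.

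For (b), $j(\nu_{\rho_k})=f(\rho_k)$ increases to $f(\rho_c)=j(\nu_{\mn})$. Apply Theorem \ref{thm:gen}(d) and Lemma \ref{lem:thin}.

For $\rho\ge1/2$, part (c) follows from Lemmas \ref{lem:strip} and \ref{lem:select}(b). For $\rho<1/2$ we squeeze. Start the $(n,1/2)$-strip from $\nu_{n,\rho}$ and average its law over time. By the monotone coupling, a limit point is a stationary distribution of that strip which dominates $\nu_{n,\rho}$. So every limit point of $\nu_{n,\rho}$ is at most $\nu_{1/2}=\nu_{\mn}$. It is stationary by (S1), so it is also at least $\nu_{\mn}$.

For (d), first let $\rho\ge1/2$. Extend $\eta_0$ to a configuration $\xi_0$ on $\Z$ that has density $\rho$ on the left as well. Let $\Lambda$ be a limit point of the time-averaged laws of $(\eta_t,\xi_t)$. It is stationary, and its second marginal is $\pi_\rho$ by the theorem just quoted.

Fix $x\ge K$. There is no discrepancy beyond $x$ at time $0$, and none is created there. So the net number of jumps of $\pm$ discrepancies across the cut at $x$ during $[0,T]$ is nonnegative. Taking expectations and dividing by $T$ gives $F_x^\pm(\Lambda)\ge0$. Thus $\Lambda$ is $\rho$-outgoing. By Lemma \ref{lem:select}(b), the time-averaged law of $\eta_t$ converges to $\nu_\rho$.

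If $\rho<1/2$, add particles to $\eta_0$ to obtain a configuration of density $1/2$. Every limit point of the time-averaged law of $\eta_t$ is then stationary and at most $\nu_{\mn}$. So it equals $\nu_{\mn}=\nu_\rho$.

In both cases, every limit point of the time-averaged law of $(\eta_t,\eta^\rho_t)$ is a stationary coupling of $\nu_\rho$ with itself. By \eqref{eq:diag} it is concentrated on the diagonal, which proves (d).
\end{proof}

\subsection{Verification of the examples}\label{sec:ex}
We begin with an observation. Suppose $\pi_\lambda$ is stationary on $\N$ for some $\lambda\le1/2$. Shifting its extremal decomposition to infinity shows that $r(\nu)=\lambda$ for almost every component $\nu$. By Lemma \ref{lem:select}(a), $\pi_\lambda=\nu_{\mn}$ and $\rho_c=1-\lambda$.

In Example \ref{ex:main}(1), a direct computation gives, for every cylinder function $g$ and $\lambda\in(0,1)$,
\[
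\int Lg\,d\pi_\lambda=\Big(\frac{\alpha(1-\lambda)-\gamma\lambda}{\lambda(1-\lambda)}-(1-q)\Big)\int(\eta(1)-\lambda)\,g(\eta)\,d\pi_\lambda .
\]
So $\pi_\lambda$ is stationary when \eqref{eq:lam} holds. That equation has a root in $(0,1/2]$ when $\alpha-\gamma\le(1-q)/2$, and the observation applies. The root is $1/2$ in the case of equality. Adding injection clocks increases $\nu_{\mn}$. So for larger $\alpha$ we have $r(\nu_{\mn})\ge1/2$, and hence $\rho_c=1/2$.

In Example \ref{ex:main}(2), write $1$ as a sum of possible jumps and perform the positive jumps first. This gives a chain from $x$ to $x+1$ inside $\N$, so Condition \ref{cond:gen} holds. The measure $\pi_\lambda$ is stationary by the averaging argument in the proof of Lemma \ref{lem:strip}. The observation covers $\lambda\le1/2$. The case $\lambda>1/2$ follows because $\nu_{\mn}$ increases with $\lambda$.

In Example \ref{ex:main}(3), each coordinate of an extremal stationary $k$-tuple is a stationary solution with an extremal law $\nu^i$. It equals $\eta^{\nu^i}$ by Theorem \ref{thm:gen}(b). By parts (a) and (c) of that theorem, these processes are nested exactly when the fluxes are ordered as stated. Conversely, every such tuple is a covariant function of the clocks, so it is ergodic and its law is extremal.

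\end{document}
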